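\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\bm}{\mathbf m}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title[Lattice gases and the entropy condition]{Driven lattice gases in several dimensions need not select the entropy solution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider conservative lattice gases on $\Z^d$, $d\ge2$, with finite range and invariant Bernoulli measures. For every polynomial flux whose values do not lie on a line, we construct such a gas whose density in the Euler scaling fails to converge to the Kru\v zkov entropy solution, even for smooth data bounded away from $0$ and $1$. This follows from a sharp formula for how slowly a disturbance can be made to enter a half-space in equilibrium.
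\end{abstract}
\maketitle

\section{Introduction}

We consider particles on $\Z^d$, $d\ge2$, whose configuration $\eta\in\{0,1\}^{\Z^d}$ evolves with the generator
\begin{equation}\label{eq:gen}
\cL F(\eta)=\sum_{z\in\Z^d}\ \sum_{\zeta\in\{0,1\}^B} q(\eta^z,\zeta)\big(F(\eta^{z,\zeta})-F(\eta)\big).
\end{equation}
Here $B$ is a finite set, $\eta^z$ is the restriction of $\eta(z+\cdot)$ to $B$, and $\eta^{z,\zeta}$ is obtained from $\eta$ by replacing $\eta^z$ with $\zeta$. The rate $q\ge0$ vanishes unless the number of particles is preserved. We call the gas \emph{admissible} if neighboring sites are exchanged at rate at least one, and every Bernoulli product measure $\nu_\rho$ is invariant. Its current and its flux are
\[
j(\eta^z)=\sum_\zeta q(\eta^z,\zeta)\sum_{x\in B}x\,\big(\zeta(x)-\eta^z(x)\big),\qquad J(\rho)=\E_{\nu_\rho}j .
\]
Thus $J\colon[0,1]\to\R^d$ is a polynomial with $J(0)=J(1)=0$. When space and time are scaled by the same large factor, the density is expected to approach the entropy solution \cite{Kr} of
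\begin{equation}\label{eq:cl}
\rho_t+\operatorname{div}J(\rho)=0 .
\end{equation}

We show that this expectation is wrong in every dimension $d\ge2$. Each polynomial flux whose values do not lie on a line is the flux of an admissible gas that does not converge to the entropy solution. The components of $J$ may all be strictly concave, the data may be smooth and bounded away from $0$ and $1$, and the rates do not depend on the scaling parameter.

The gas is a reversible perturbation of an attractive process. In the attractive part a particle looks a finite number of steps ahead for an empty site. The perturbation rearranges the particles in a large box. It pushes any deviation from a given density backwards, and it does so only when the Boltzmann entropy of the box increases. This slows a front down as much as the second law permits, which can be more than Oleinik's condition permits.

For attractive systems, convergence to the entropy solution goes back to Rost \cite{Ro}. It was proved in all dimensions, for exclusion and zero-range type processes, by Rezakhanlou \cite{Re}. See \cite{BGRS} for a general one-dimensional theory and \cite{SSS} for a recent example with a non-convex flux. Without attractiveness, the relative entropy method of Yau \cite{Y1} applies as long as the solution is smooth; see \cite{KL}. Compensated compactness reaches beyond shocks in one dimension, at the price of a microscopic viscosity that diverges in the limit \cite{FT,FN}. Whether the entropy solution is the limit of a fixed non-attractive dynamics is a long-standing question, and the classical shock selection rules are used for such systems in physics, e.g., in \cite{PS}. Shocks that dissipate one entropy but violate Oleinik's condition are well known from diffusive--dispersive equations \cite{JMS,LF}.

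\medskip
The argument runs as follows. Fix $a\in(0,1)$ and a primitive vector $n\in\Z^d$, and put $f=n\cdot J$. Write
\[
H(\rho|b)=\rho\log\frac\rho b+(1-\rho)\log\frac{1-\rho}{1-b},\qquad h=H(\,\cdot\,|a),
\]
and define
\begin{equation}\label{eq:VW}
V(b)=\frac{f(b)-f(a)}{b-a},\qquad
W(b)=\frac1{H(a|b)}\int_a^b V(\rho)(\rho-a)h''(\rho)\,d\rho .
\end{equation}
Since $H(a|b)=\int_a^b(\rho-a)h''\,d\rho$, the number $W(b)$ is an average of $V$ between $a$ and $b$. Both functions are continuous on $[0,1]$, and they agree at $0$, $a$ and $1$. Set
\[
\sigma=\max_{[0,1]}V,\qquad s_*=\max_{[0,1]}W\le\sigma .
\]
An entropy shock can enter the state $a$ with speed $\sigma$. The quotient $W$ of relative entropy flux and relative entropy is familiar from the stability theory of Dafermos \cite{Da}.

In Section \ref{sec:model} we construct, for any $s>s_*$, an admissible gas with flux $J$. Start it from any law that is $\nu_a$ on $\{n\cdot x>0\}$. In Section \ref{sec:speed} we couple it to a stationary copy $\xi_t$ and prove, in Theorem \ref{thm:speed}, that
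\[
\Prob\big(\eta_t(x)\ne\xi_t(x)\big)\le Ce^{-\sqrt t},\qquad n\cdot x\ge st .
\]
The proof is a weighted $L^1$ estimate for $\eta-\xi$. The estimate fails where $\xi$ has a rare fluctuation, and we show that no path can spend much time at such places. This step needs $d\ge2$.

In Section \ref{sec:limit} we show that no admissible gas has this property for $s<s_*$. We also show that $s_*<\sigma$ for a suitable $n$. This gives the main result, Theorem \ref{thm:main}. It includes the statement that, for suitable Riemann data, the mean density stays close to an explicit shock that violates Oleinik's condition.

\section{The model}\label{sec:model}

Let $J\ne0$ be a polynomial with $J(0)=J(1)=0$. After a change of basis in $\Z^d$ we may assume that $n=e_1$, so that $f=J_1$. Let $\mathcal E$ consist of the unit vectors of the old and the new basis. We write $|\cdot|$ for the maximum norm and put $K=3\deg J$.

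There are four parameters, which will be chosen in this order: a small $\beta\in(0,1]$, a large integer $R\ge4K$, a large $\gamma$, and a large square $L=\ell^2$. Constants $C,c>0$ do not depend on these parameters unless indicated by a subscript. The symbol $o(1)$ refers to $L\to\infty$ with $\beta,R,\gamma$ fixed, uniformly in the configurations. Put
\[
w(x)=e^{\beta x_1/L}.
\]
The dynamics has three parts.

\emph{Exchanges.} For $x\in\Z^d$ and $e\in\mathcal E$, the sites $x$ and $x+e$ are exchanged at rate one.

\emph{Look-ahead moves.} These are the $k$-step exclusion moves of Guiol \cite{Gu}. The polynomials $P_k(\rho)=\sum_{i=1}^k i\rho^i(1-\rho)$ vanish at $0$ and $1$ and have degree $k+1$. Hence we can write
\[
J_\alpha=\sum_{1\le k<\deg J}\kappa_{k\alpha}P_k,\qquad \alpha=1,\dots,d .
\]
For each $k$, $\alpha$ and $x_0$, at rate $|\kappa_{k\alpha}|/(2L)$, draw a path $x_0,\dots,x_k$ with independent steps, uniform on
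\[
2L\operatorname{sign}(\kappa_{k\alpha})e_\alpha+\{-L,\dots,L\}^d .
\]
The sites of the path are distinct. If $x_0$ is occupied, its particle moves to the first empty site of the path, if there is one. Call this map $T$. The particle moves to $x_i$ precisely when
\[
\Pi_i(\eta)=\eta(x_0)\cdots\eta(x_{i-1})\big(1-\eta(x_i)\big)
\]
equals one. (Here subscripts number the points of the path.)

\emph{Rearrangements.} Let
\[
\Lambda=\{0,\dots,RL-1\}^d,\qquad \Lambda^\circ=\{KL,\dots,(R-K)L-1\}^d .
\]
Their rescaled versions are $Q=[0,R]^d$ and $Q^\circ=[K,R-K]^d$. We identify functions on $\Lambda$ with step functions on $Q$, where $w(y)=e^{\beta y_1}$.

Divide $\Lambda$ into \emph{cells}, namely segments of $\ell$ sites parallel to $e_2$. On cell $i$ the weight $w$ has a constant value $w_i$. Let $\bm=(m_i)$ be the numbers of particles in the cells, and define
\[
Z(\bm)=\prod_i\binom{\ell}{m_i},\qquad \Gamma(\bm)=\sum_i w_i|m_i-a\ell| .
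\]
Let $u_\bm$ be the function on $Q$ equal to $m_i/\ell$ on cell $i$. If $\bm$ and $\bm'$ have the same total, then by Stirling's formula
\begin{equation}\label{eq:stirling}
\begin{aligned}
L^{-d}\Gamma(\bm)&=\int_Qw|u_\bm-a|+o(1),\\
L^{-d}\log\frac{Z(\bm')}{Z(\bm)}&=\int_Q\big(h(u_\bm)-h(u_{\bm'})\big)+o(1).
\end{aligned}
\end{equation}

Fix continuous functions $u_p\colon Q\to[0,1]$, $p\ge1$, that are dense in $L^1(Q;[0,1])$. For each $p$, choose a componentwise increasing chain of count vectors with totals $0,1,\dots,|\Lambda|$. We require it to contain the vector whose $i$th entry is the integer part of $\ell u_p$, evaluated at the first site of cell $i$. Let $\bm^p$ be the member of this chain with the same total as $\bm$. With $\eps_L=L^{-1/20}$, put
\begin{equation}\label{eq:A}
A_p(\bm)=\min\Big\{1,\ \Big(\frac{\Gamma(\bm)-\Gamma(\bm^p)}{L^d}-\eps_L\Big)^+,\ \Big(\frac1{L^d}\log\frac{Z(\bm^p)}{Z(\bm)}-\eps_L\Big)^+\Big\}.
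\end{equation}

Let $\gamma_L=\gamma/(L|\Lambda^\circ|)$. A \emph{forward move} occurs in $\Lambda$ at rate $\gamma_L$. We draw $p$ with probability $2^{-p}$ and accept it with probability $A_p(\bm)$. The new configuration is uniform among those with counts $\bm^p$ if $p$ is accepted, and among those with counts $\bm$ otherwise.

We also add \emph{reverse moves}. For each $p$, each $\zeta$ with counts $\bm$, and each $\zeta'$ with counts $\bm^p$, we let $\zeta'$ jump to $\zeta$ at rate $\gamma_L2^{-p}A_p(\bm)/Z(\bm^p)$. For large $L$, the total rate of reverse moves from any configuration is at most
\begin{equation}\label{eq:reverse}
\gamma_L(\ell+1)^{|\Lambda|/\ell}e^{-\eps_LL^d}\le\gamma_Le^{-L}.
\end{equation}
The same rules are used in every translate $z+\Lambda$.

\begin{lemma}
This lattice gas is admissible and has flux $J$.
\end{lemma}
\begin{proof}
Exchanges and rearrangements have symmetric rates and conserve particles. Hence they are reversible for every $\nu_\rho$ and carry no flux.

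Consider the move to $x_i$ along a given path, on a large torus. The indicator that it can be applied to $\eta$, minus the indicator that $\eta$ can result from it, is
\[
\eta(x_0)\cdots\eta(x_{i-1})-\eta(x_1)\cdots\eta(x_i).
\]
This vanishes after summing over $x_0$ and averaging over the steps. So the total rates into and out of $\eta$ agree, and $\nu_\rho$ is invariant on large tori, hence on $\Z^d$. The move has probability $\rho^i(1-\rho)$ and mean displacement $2Li\operatorname{sign}(\kappa_{k\alpha})e_\alpha$. The flux is therefore $\sum\kappa_{k\alpha}P_ke_\alpha=J$.
\end{proof}

We couple two copies $\eta,\xi$ as follows. They use the same exchanges and the same paths. They make forward moves together, with the same $p$ and the same uniform variable for acceptance. Each cell is then refilled in a common random order, so that the number of discrepancies in it is the absolute difference of the two new counts. Reverse moves are made together if the copies agree in the box, and independently otherwise.

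This defines a finite-range particle system \cite[Ch.~I]{Li}, whose generator we denote by $\tilde\cL$. We write
\[
\eta^+=\max\{\eta,\xi\},\qquad \eta^-=\min\{\eta,\xi\},\qquad D=|\eta-\xi| .
\]

\section{The speed of a disturbance}\label{sec:speed}

\subsection{Stability estimates}
Call a weight $\omega>0$ \emph{regular} if $\log(\omega/w)$ has Lipschitz constant at most $2L^{-6/5}$. Define
\begin{equation}\label{eq:v}
v(x)=\sum_{k,\alpha}\frac{|\kappa_{k\alpha}|}2\sum_{i=1}^k\sum_{l=0}^i
\E\Big[\frac{w(x_i)-w(x_0)}{w(x)}\int_0^1\partial_l\Pi_i(\eta^-+\theta D)\,d\theta\Big].
\end{equation}
Here $\partial_l$ is the derivative with respect to the occupation of $x_l$, and the expectation is over the path, translated so that $x_l=x$. Clearly $|v|\le C\beta$.

\begin{lemma}\label{lem:L1}
Let $\omega$ be regular and $\sum\omega D<\infty$. Exchanges and look-ahead moves contribute at most $L^{-1}\sum_x\omega(x)D(x)(v(x)+o(1))$ to $\tilde\cL\sum\omega D$.
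\end{lemma}
\begin{proof}
Exchanges contribute
\[
\sum_xD(x)\sum_{e\in\mathcal E}\big(\omega(x+e)+\omega(x-e)-2\omega(x)\big)=O(L^{-6/5})\sum\omega D .
\]

The map $T$ preserves order. Indeed, let $\zeta\le\zeta'$. If $\zeta(x_0)=0$, then $T\zeta=\zeta\le T\zeta'$. If $\zeta(x_0)=1$, the site filled in $\zeta$, if any, is either occupied in $\zeta'$ or is filled in $\zeta'$ as well. Moreover, $x_0$ is emptied in $\zeta$ whenever it is emptied in $\zeta'$.

As in Crandall--Tartar \cite{CT}, it follows that $|T\eta-T\xi|\le T\eta^+-T\eta^-$. So $\sum\omega D$ increases by at most
\[
\sum_{i=1}^k\big(\omega(x_i)-\omega(x_0)\big)\big(\Pi_i(\eta^+)-\Pi_i(\eta^-)\big),
\]
where
\[
\Pi_i(\eta^+)-\Pi_i(\eta^-)=\sum_{l=0}^iD(x_l)\int_0^1\partial_l\Pi_i(\eta^-+\theta D)\,d\theta .
\]
Sum over $x=x_l$ instead of $x_0$. Replacing $(\omega(x_i)-\omega(x_0))/\omega(x)$ by the same quotient for $w$ costs $O(L^{-1/5})$.
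\end{proof}

For $u^\pm\colon Q\to[0,1]$ and $y\in Q^\circ$, define $v[u^+,u^-](y)$ by \eqref{eq:v}, with $u^\pm$ in place of $\eta^\pm$ and with steps uniform on $\pm2e_\alpha+[-1,1]^d$. We need two properties of this function.

First, as $L\to\infty$,
\begin{equation}\label{eq:weak}
\eta^\pm\overset{*}{\rightharpoonup}u^\pm\text{ in }L^\infty(Q)\quad\Longrightarrow\quad
\max_{x\in\Lambda^\circ}\big|v(x)-v[u^+,u^-](x/L)\big|\to0 .
\end{equation}
Indeed, $\partial_l\Pi_i$ is a tensor product of functions of the points $x_{l'}$, $l'\ne l$, and it is integrated against a bounded kernel. Such products converge weak-$*$, and the kernels converge in $L^1$ whenever $x/L$ converges.

Second, for $y\in Q^\circ$,
\begin{multline}\label{eq:local}
\Big|v[u^+,u^-](y)-\beta\int_0^1f'\big((1-\theta)u^-(y)+\theta u^+(y)\big)\,d\theta\Big|\\
\le C\beta^2+C\beta\sum_\pm\sup_{|y'-y|\le K}|u^\pm(y')-u^\pm(y)| .
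\end{multline}
To see this, freeze $u^\pm$ at $y$ and expand the exponentials to first order. Then use that $\sum_l\partial_l\Pi_i$, evaluated at a constant $\rho$, is the derivative of $\rho^i(1-\rho)$.

\subsection{Entropy estimates}
Call $u\colon Q\to[0,1]$ \emph{extremal} if it minimizes $\int_Qw|u'-a|$ among all $u'\colon Q\to[0,1]$ with $\int u'=\int u$ and $\int h(u')\le\int h(u)$. The speed $s_*$ enters through the following lemma.

\begin{lemma}\label{lem:extremal}
There are constants $C_0$ and $C_\beta$, independent of $R$, such that every extremal $u$ satisfies
\[
\int_{Q^\circ}w\Delta\,(v-\beta s_*)\le C_0\beta^2\int_Qw\Delta+C_\beta\int_{Q\setminus Q^\circ}w\Delta .
\]
Here $\Delta=|u-a|$ and $v=v[\max\{u,a\},\min\{u,a\}]$.
\end{lemma}
\begin{proof}
Suppose that $u$ is not constant. Then its mean lies in $(0,1)$, and $\int h(u)$ exceeds the entropy of the constant function with this mean. The minimal cost is therefore a finite convex function of the prescribed mass and the entropy bound, near their given values.

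A subgradient of this function gives multipliers $\lambda\ge0$ and $\mu\in\R$ such that, for almost every $y$, the value $u(y)$ minimizes $w(y)|\rho-a|+\lambda h(\rho)-\mu\rho$ over $\rho\in[0,1]$. If $\lambda>0$, this means
\begin{equation}\label{eq:EL}
\lambda h'(u)=\operatorname{sign}(\mu)\,(|\mu|-w)^+ .
\end{equation}
If $\lambda=0$, then $u=a$ where $w>|\mu|$. Where $w<|\mu|$, we have $u=1$ or $u=0$ according to the sign of $\mu$.

In all cases, including constant $u$, the function $u$ depends only on $y_1$, the sign of $u-a$ does not change, and $\Delta$ is non-increasing. It thus suffices to prove the one-dimensional inequality, and we write $y$ for $y_1$.

By \eqref{eq:local} and $\Delta\le1$,
\[
\int_K^{R-K}w\Delta\,(v-\beta V(u))\le C\beta^2\int_0^Rw\Delta+C\beta\int_K^{R-K}w(y)\big(\Delta(y-K)-\Delta(y+K)\big)\,dy .
\]
The last integral equals
\[
e^{\beta K}\int_0^{R-2K}w\Delta-e^{-\beta K}\int_{2K}^Rw\Delta\le C\beta\int_0^Rw\Delta+C\int_0^Kw\Delta ,
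\]
where we used the monotonicity of $\Delta$. As $V$ is bounded, it remains to show that
\begin{equation}\label{eq:I}
I:=\int_0^Rw\Delta\,(V(u)-s_*)\,dy\le C_\beta\int_{R-K}^Rw\Delta .
\end{equation}

Assume first that $u$ is not constant and $|\mu|\le e^{\beta R}$. If $\lambda=0$, then $I\le0$, because $V(0),V(1)\le s_*$. If $\lambda>0$, then $u$ runs monotonically from $u(0)$ to $a$, and \eqref{eq:EL} gives $\beta w\,dy=\lambda h''(u)|du|$ where $u\ne a$. Thus
\[
I=\frac\lambda\beta\int_a^{u(0)}(V(\rho)-s_*)(\rho-a)h''(\rho)\,d\rho=\frac\lambda\beta H(a|u(0))\big(W(u(0))-s_*\big)\le0 .
\]

Otherwise, either $u$ is constant, or $\lambda>0$ and $|\mu|>e^{\beta R}$. In the latter case
\[
|h'(u(y))|\ge(1-e^{-\beta K/2})\,|h'(u(0))|,\qquad y\le R-K/2 .
\]
Since $|\rho-a|$ is comparable to $\min\{1,|h'(\rho)|\}$, in both cases $\Delta(0)\le C_\beta\Delta(y)$ for these $y$. Now $I\le C\Delta(0)e^{\beta R}/\beta$ gives \eqref{eq:I}.
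\end{proof}

We enlarge $C_0$ so that $v[a,a]\le\beta V(a)+C_0\beta^2$, which is possible by \eqref{eq:local}.

Let $\bm$ and $\tilde\bm$ denote the counts of $\eta$ and $\xi$ in a box. The box is \emph{good} if
\begin{equation}\label{eq:good}
\sum_i|\tilde m_i-a\ell|\le L^{d-1/15}.
\end{equation}
A site is \emph{bad} if it belongs to a box that is not good. These notions depend only on $\xi$. Let $G$ be the expected decrease of $\sum_\Lambda wD$ in one coupled forward move in $\Lambda$.

\begin{lemma}\label{lem:box}
Given $\beta$ and $R$, there is a $\gamma$ such that the following holds for all large $L$. If $\Lambda$ is good, then for every $\eta$ we have $G\ge0$ and
\begin{equation}\label{eq:box}
\sum_{\Lambda^\circ}wD\,(v-\beta s_*)\le\gamma G+2C_0\beta^2\sum_\Lambda wD+C_\beta\sum_{\Lambda\setminus\Lambda^\circ}wD .
\end{equation}
\end{lemma}
\begin{proof}
For large $L$, \eqref{eq:good} gives $2\Gamma(\tilde\bm)\le\eps_LL^d$. In particular $\xi$ rejects every $p$. Put
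\[
D_0=\sum_iw_i|m_i-\tilde m_i|\le\sum_\Lambda wD,\qquad\text{so that}\quad |D_0-\Gamma(\bm)|\le\Gamma(\tilde\bm).
\]
If $\eta$ rejects, the new value of $\sum_\Lambda wD$ is $D_0$. If $\eta$ accepts $p$, then by \eqref{eq:A} the new value is at most
\[
\Gamma(\bm^p)+\Gamma(\tilde\bm)\le\Gamma(\bm)-(\eps_L+A_p(\bm))L^d+\Gamma(\tilde\bm)\le D_0-A_p(\bm)L^d .
\]
Hence
\begin{equation}\label{eq:G}
G\ge\Big(\sum_\Lambda wD-D_0\Big)+L^d\sum_p2^{-p}A_p(\bm)^2\ge0 .
\end{equation}

Suppose that \eqref{eq:box} fails along a sequence with $\gamma\to\infty$ and $L\to\infty$. Then $D\not\equiv0$ on $\Lambda$, and $L^{-d}G\to0$. By \eqref{eq:good}, $\xi\overset*\rightharpoonup a$. Passing to a subsequence, we have
\[
\eta\overset*\rightharpoonup u,\qquad D\overset*\rightharpoonup\Delta,\qquad\int_Qh(u_\bm)\to S .
\]
Then also $u_\bm\overset*\rightharpoonup u$, and
\[
\Delta\ge|u-a|,\qquad S\ge\int_Qh(u),\qquad \eta^\pm\overset*\rightharpoonup\tfrac12(u+a\pm\Delta).
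\]

If $\Delta=0$, then $\eta^\pm\overset*\rightharpoonup a$. By \eqref{eq:weak} and $V(a)\le s_*$, eventually $v\le\beta s_*+2C_0\beta^2$ on $\Lambda^\circ$. Then \eqref{eq:box} holds, a contradiction.

Assume now that $\Delta\neq0$. From \eqref{eq:G} we get $L^{-d}\Gamma(\bm)\to\int w\Delta$, and $A_p(\bm)\to0$ for every $p$. We claim that
\begin{equation}\label{eq:claim}
\int w\Delta\le\int w|u'-a|\qquad\text{whenever}\quad\int u'=\int u,\quad\int h(u')\le S .
\end{equation}

Suppose that $\int h(u')<S$ and that the inequality fails. By the construction of the chains,
\[
\limsup\|u_{\bm^p}-u_p\|_{L^1}\le\Big|\int u-\int u_p\Big|\le\|u'-u_p\|_{L^1}.
\]
Choose $u_p$ close enough to $u'$. Then \eqref{eq:stirling} and the uniform continuity of $h$ show that $\liminf A_p(\bm)>0$, which is impossible.

If $\int h(u')=S$ and $u'$ is not constant, apply the preceding case to convex combinations of $u'$ and its mean. If $\int h(u')=S$ and $u'$ is constant, then $h''\ge4$ forces $u_\bm\to u'$ in $L^2$, and \eqref{eq:claim} is an equality. This proves the claim.

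Taking $u'=u$ shows that $\Delta=|u-a|$. Hence $u$ is extremal, and $\eta^\pm$ converge to $\max\{u,a\}$ and $\min\{u,a\}$. Divide the violated inequality by $L^d$, drop $\gamma G\ge0$, and pass to the limit using \eqref{eq:weak}. As $\int w\Delta>0$, the result contradicts Lemma \ref{lem:extremal}.
\end{proof}

\begin{lemma}\label{lem:drift}
For every $s_1>s_*$ there are $\beta,R,\gamma$ such that the following holds for all large $L$. If $\omega$ is regular and $\sum\omega D<\infty$, then
\[
\tilde\cL\sum_x\omega(x)D(x)\le\frac1L\sum_x\omega(x)D(x)\big(\beta s_1+L^{1/20}\one_{\{x\text{ is bad}\}}\big).
\]
\end{lemma}
\begin{proof}
Let $Y_z$ be $\sum_{z+\Lambda^\circ}\omega D(v-\beta s_*)$ plus $\gamma$ times the expected increase of $\sum_{z+\Lambda}\omega D$ in a forward move in $z+\Lambda$. Reverse moves create discrepancies only in boxes that already contain one. Therefore Lemma \ref{lem:L1} and \eqref{eq:reverse} give
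\begin{equation}\label{eq:Y}
L\,\tilde\cL\sum\omega D\le(\beta s_*+o(1))\sum\omega D+\frac1{|\Lambda^\circ|}\sum_zY_z .
\end{equation}

On $z+\Lambda$ we have $\omega(x)=\omega(z)w(x-z)(1+o(1))$. So for a good box, Lemma \ref{lem:box} yields
\[
Y_z\le(2C_0\beta^2+o(1))\sum_{z+\Lambda}\omega D+C_\beta\sum_{z+(\Lambda\setminus\Lambda^\circ)}\omega D .
\]

Next consider an arbitrary box, containing $\delta$ discrepancies. Then $\sum_i|m_i-\tilde m_i|\le\delta$, and $\sum_i|m^p_i-\tilde m^p_i|\le\delta$ because the chains are increasing. If both copies accept or both reject, at most $\delta$ discrepancies remain.

Changing one count by one changes $\Gamma$ by at most $e^{\beta R}$ and $\log Z$ by at most $\log\ell$. So the probability that exactly one copy accepts is at most $C_R\,\delta L^{-d}\log L$. In that event at most $R^dL^d$ discrepancies arise. Hence for every box
\[
Y_z\le C_{R,\gamma}\log L\sum_{z+\Lambda}\omega D .
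\]

Each site lies in $|\Lambda|\le2^d|\Lambda^\circ|$ boxes, and in the boundary layer of $|\Lambda|-|\Lambda^\circ|$ of them. Inserting the two bounds in \eqref{eq:Y}, we find that the coefficient of $\omega(x)D(x)$ is at most
\[
\beta s_*+2^{d+1}C_0\beta^2+C_\beta\Big(\frac{R^d}{(R-2K)^d}-1\Big)+o(1)+2^dC_{R,\gamma}\log L\,\one_{\{x\text{ is bad}\}} .
\]
Choose $\beta$ small, then $R$ large, then $\gamma$ from Lemma \ref{lem:box}.
\end{proof}

\subsection{Equilibrium along paths}
Let $\xi_t$ be stationary with law $\nu_a$. We show that bad sites are rare along all paths at once. Multiscale estimates of this kind were developed for independent walkers by Kesten and Sidoravicius \cite{KS}, and for symmetric exclusion in \cite{dS}. Here we have only the Dirichlet form to work with. The length of a piecewise constant path in $\Z^d$ is the sum of the norms of its jumps.

\begin{lemma}\label{lem:paths}
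Let $L$ be large, depending on $R$, and let $t$ be large, depending on $R$ and $L$. For each $y\in\Z^d$ the following holds with probability at least $1-e^{-\sqrt t}$. Every path $\pi\colon[0,t]\to\Z^d$ with $\pi(t)=y$ and length at most $L^{1/4}t$ satisfies
\[
\int_0^t\one_{\{\pi(t')\text{ is bad for }\xi_{t'}\}}\,dt'\le L^{-1/15}t .
\]
\end{lemma}
\begin{proof}
Let $B(x,r)=\{x':|x'-x|\le r\}$, and let $\xi^r(x)$ be the average of $\xi$ over this cube. Use the scales $r=2^iRL$, $i\ge0$, up to the first one $\bar r$ that is at least $t$. Put $\delta_r=r^{-1/10}$.

For $r<\bar r$, call $x$ \emph{$r$-uneven} if $|\xi^r(x)-\xi^{2r}(x)|>\delta_r$. For $r=RL$, call $x$ $r$-uneven also if some box containing $x$ has $\sum_i|\tilde m_i-\ell\xi^r(x)|>\delta_rr^d$. Finally, call $x$ $\bar r$-uneven if $|\xi^{\bar r}(x)-a|>\delta_{\bar r}$.

If $x$ is uneven at no scale, then the left-hand side of \eqref{eq:good} is at most $CR^dL^{d-1/10}$ for every box containing $x$. So for large $L$, a bad site is uneven at some scale.

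\emph{Static bound.} For $r<\bar r$, let $E_r(z)$ be the event that $B(z,2r)$ contains an $r$-uneven site. It depends only on the sites of $B(z,4r)$.

We use the bounded differences inequality \cite{Mc}. If a function of independent variables changes by at most $c_i$ when the $i$th variable changes, then it exceeds its mean by $u$ with probability at most $\exp(-2u^2/\sum c_i^2)$. Under any $\nu_\rho$, the difference $\xi^r(x)-\xi^{2r}(x)$ has mean zero and $c_i\le Cr^{-d}$. The sum over cells has mean at most $C\ell^{-1/2}r^d\le\delta_rr^d/2$ and $c_i\le2$. Thus
\[
\nu_\rho(E_r(z))\le Cr^{2d}\exp(-cr^{d-1/5}).
\]
The uniform measure with $N$ particles in $B(z,4r)$ is at most $|B(z,4r)|+1$ times $\nu_\rho$, where $\rho=N/|B(z,4r)|$. Hence $E_r(z)$ has probability at most $\exp(-r^{d-1/4})$ under each such measure.

\emph{Dynamic bound.} Yau's logarithmic Sobolev inequality \cite{Y2} concerns the uniform measure with a given number of particles in a cube of side $r$. It states that the entropy of $g^2$ is at most $Cr^2$ times the nearest-neighbor exchange Dirichlet form of $g$, uniformly in the number of particles.

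Let $g$ be a local function with $\E_{\nu_a}g^2=1$. Since $\nu_a$ is invariant, $\mathcal D(g)=-\E_{\nu_a}g\cL g$ is a sum of non-negative contributions from the individual moves, so it dominates the exchange form. Condition on the exterior of $B(z,4r)$ and on the number of particles inside. The entropy inequality \cite[App.~1, \S8]{KL} then gives
\[
r^{d-1/4}\,\E_{\nu_a}\big[g^2\one_{E_r(z)}\big]\le1+C_1r^2\mathcal D(g).
\]
Put $\lambda_r=r^{-1/4}/C_1$. Because $d\ge2$, we obtain
\[
\lambda_r\E_{\nu_a}\big[g^2\one_{E_r(z)}\big]-\mathcal D(g)\le\lambda_rr^{-7/4}.
\]
Local functions form a core, so the Feynman--Kac semigroup of $\cL+\lambda_r\one_{E_r(z)}$ has norm at most $\exp(\lambda_rr^{-7/4}t)$ on $L^2(\nu_a)$; cf.~\cite[App.~1, \S7]{KL}. Consequently, for any deterministic piecewise constant $z(\cdot)$,
\begin{equation}\label{eq:FK}
\Prob\Big(\int_0^t\one_{E_r(z(t'))}(\xi_{t'})\,dt'>\delta_rt\Big)\le e^{-\lambda_r(\delta_r-r^{-7/4})t}\le\exp(-ctr^{-7/20}).
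\end{equation}

\emph{Counting paths.} For $r<\bar r$, divide $[0,t]$ into $I=\lceil t/\sqrt r\,\rceil\le2t/\sqrt r$ equal intervals. Given $\pi$, let $z_0,\dots,z_I\in r\Z^d$ be the points nearest to its positions at the division times, with a fixed rule for ties. Then $z_I$ is determined by $y$, and
\[
\sum_i|z_{i+1}-z_i|\le L^{1/4}t+2rI\le3rI .
\]
There are at most $C^I$ such sequences. Since $7/20<1/2$, we can take a union bound in \eqref{eq:FK}. Outside an event of probability at most $\exp(-ct^{13/20})$, the integral in \eqref{eq:FK} is at most $\delta_rt$ for all of these sequences.

The path $\pi$ travels farther than $r$ in at most $L^{1/4}t/r$ of the intervals. In each other interval it stays in the corresponding cube $B(z_i,2r)$. So it spends time at most $(\delta_r+L^{1/4}r^{-1/2})t$ at $r$-uneven sites.

At the top scale, the expected time during which $B(y,L^{1/4}t)$ contains an $\bar r$-uneven site is at most $Ct(L^{1/4}t)^d\exp(-ct^{d-1/5})$. By Markov's inequality this time is at most one, except with probability $e^{-t}$.

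Summing over the $O(\log t)$ scales bounds the time at bad sites by $CL^{-1/10}t+1\le L^{-1/15}t$, with the stated probability.
\end{proof}

\begin{theorem}\label{thm:speed}
Let $d\ge2$, and let $J\neq0$ be a polynomial with $J(0)=J(1)=0$. Let $a\in(0,1)$, let $n\in\Z^d$ be primitive, and let $s>s_*$. There are an admissible gas with flux $J$ and a constant $C'$ with the following property. If the law of $\eta_0$ restricted to $\{n\cdot x>0\}$ is $\nu_a$, then $\eta_t$ can be coupled to the stationary process $\xi_t$ with law $\nu_a$ so that
\[
\Prob\big(\eta_t(y)\ne\xi_t(y)\big)\le C'e^{-\sqrt t}\qquad\text{for all }t\ge0\text{ and }n\cdot y\ge st .
\]
\end{theorem}
\begin{proof}
Take $n=e_1$ and $s_*<s_1<s$. Choose the parameters as in Lemmas \ref{lem:drift} and \ref{lem:paths}, with $L^{-1/60}<\beta(s-s_1)$. Let $\xi_0=\eta_0$ on $\{x_1>0\}$, and sample $\xi_0$ independently elsewhere. Define
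\[
\tau_t(x)=\sup_{\pi:\ \pi(t)=x}\Big(\int_0^t\one_{\{\pi(t')\text{ is bad for }\xi_{t'}\}}\,dt'-L^{-1/4}\operatorname{length}(\pi)\Big).
\]
This process is adapted and non-negative. It is $L^{-1/4}$-Lipschitz in $x$ and $1$-Lipschitz in $t$. Extending a path by a constant piece shows that $\partial_t\tau_t(x)\ge\one_{\{x\text{ is bad}\}}$ for almost every $t$.

Fix $y$. The weight
\[
\omega_t(x)=w(x)\exp\big(-L^{-19/20}\tau_t(x)-L^{-6/5}|x-y|\big)
\]
is regular. Put $\Phi(t)=\E\sum_x\omega_t(x)D_t(x)$. Then $\Phi(0)\le C_2$, where $C_2$ depends on the parameters but not on $y$.

No move creates a discrepancy unless there is one within distance $RL$. Gronwall's inequality therefore gives $\E D_t(x)\le\min\{1,e^{C_3t-x_1}\}$ with a constant $C_3$ depending on the parameters. So $\Phi$ is finite, and Dynkin's formula may be summed over $x$.

The time derivative of $\omega_t$ cancels the bad term in Lemma \ref{lem:drift}. Thus $\Phi'\le\beta s_1\Phi/L$ almost everywhere, and $\Phi(t)\le C_2e^{\beta s_1t/L}$.

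Paths longer than $L^{1/4}t$ do not contribute to $\tau_t(y)$. Hence $\tau_t(y)\le L^{-1/15}t$ on the event in Lemma \ref{lem:paths}. On this event
\[
\omega_t(y)\ge\exp\big((\beta y_1-L^{-1/60}t)/L\big).
\]
For $y_1\ge st$ and large $t$ we conclude that
\[
\Prob(D_t(y)=1)\le e^{-\sqrt t}+C_2\exp\big(-(\beta(s-s_1)-L^{-1/60})t/L\big).\qedhere
\]
\end{proof}

\section{The limit}\label{sec:limit}

We first show that $s_*$ is optimal. By \emph{Riemann data} $(b,a)$ we mean the product measure with density $b$ on $\{n\cdot x\le0\}$ and density $a$ on $\{n\cdot x>0\}$. For such data, $\E\eta_t(x)$ depends only on $k=n\cdot x$, and we denote it by $\bar u_t(k)$.

\begin{proposition}\label{prop:lower}
Start any admissible gas with flux $J$ from Riemann data $(b,a)$, where $b\in(0,1)\setminus\{a\}$. If $\sup_{k\ge st}|\bar u_t(k)-a|\to0$ as $t\to\infty$, then for every $M$
\[
\limsup_{t\to\infty}\frac1t\sum_{-Mt\le k<st}H(\bar u_t(k)|b)\le(s-W(b))H(a|b).
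\]
In particular $s\ge W(b)$, so no admissible gas satisfies the conclusion of Theorem \ref{thm:speed} with $s<s_*$.
\end{proposition}
\begin{proof}
Take $n=e_1$. In this proof constants may depend on the gas, and $o(1)$ refers to $t\to\infty$. Since the rates are bounded and of finite range, there is a $v_0>|s|$ such that data farther away than $v_0t$ affect local expectations up to time $t$ only by $o(1)$.

Let $X\ge\max\{5v_0,M\}$. Let $\varphi$ be smooth and monotone, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\theta(y)=-h'(b)\varphi(y/X)$, and define
\[
\varrho(y)=b\quad(y\le0),\qquad h'(\varrho(y))=h'(b)+\theta(y)\quad(y>0).
\]
Thus $\varrho=a$ on $(0,X]$, and $\varrho$ returns to $b$ on $[X,2X]$ with slope $O(1/X)$.

Run the gas for time $t$ from the product measure with density $\varrho(x_1/t)$, and let $\tilde u(k)$ be the resulting mean density. Then $\tilde u(k)=\bar u_t(k)+o(1)$ for $k\le3v_0t$.

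Relative entropy with respect to $\nu_b$ does not increase in time, and it dominates the sum of the one-site relative entropies. Apply this to the initial measure modified to have density $b$ wherever $\max_{\alpha\ge2}|x_\alpha|>Yt$. Letting $t\to\infty$ and then $Y\to\infty$, we get
\begin{equation}\label{eq:upper}
\frac1t\sum_{|k|\le3Xt}H(\tilde u(k)|b)\le\int_0^\infty H(\varrho|b)\,dy+o(1).
\end{equation}

Next we compute the current. Fix $y\ge2v_0$ and $t'\le t$. Consider a cube of side $t$ with first coordinates in $[yt,(y+1)t]$. Outside its $v_0t$-neighborhood, replace the initial density by $\varrho(y)$. The relative entropy with respect to $\nu_{\varrho(y)}$ is then $O(t^d/X^2)$ at all times.

Use superadditivity over disjoint translates of $B$, and Pinsker's inequality. They show that $|\E j_1(\eta^z_{t'})-f(\varrho(y))|$, averaged over $z$ in the cube, is at most $C/X+o(1)$.

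Let $\Theta=\theta\chi$, where $\chi$ increases smoothly from $0$ on $(-\infty,2v_0]$ to $1$ on $[3v_0,\infty)$. The total variation of $\Theta$ is $2|h'(b)|$. Conservation of particles and the estimate of the current give
\[
\frac1t\sum_k\Theta(k/t)\big(\tilde u(k)-\varrho(k/t)\big)=\int\Theta'f(\varrho)\,dy+O(1/X)+o(1).
\]
Here
\[
\int\Theta'f(\varrho)\,dy=-h'(b)f(a)+\int_a^bfh''\,d\rho=W(b)H(a|b).
\]

For $st\le k\le3v_0t$ we have $\tilde u(k)=a+o(1)$. For $k>3v_0t$, convexity gives $H(\tilde u|b)\ge H(\varrho|b)+\Theta\,(\tilde u-\varrho)$. Hence
\[
\frac1t\sum_{st\le k\le3Xt}H(\tilde u(k)|b)\ge\int_0^\infty H(\varrho|b)\,dy+(W(b)-s)H(a|b)-\frac CX-o(1).
\]
Subtract this from \eqref{eq:upper}, and let $t\to\infty$ and then $X\to\infty$.
\end{proof}

Recall Oleinik's condition. A jump from $b$ on the left to $a$ on the right, with speed $V(b)$, is an entropy solution if and only if $V\le V(b)$ between $a$ and $b$.

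\begin{theorem}\label{thm:main}
Let $d\ge2$. Let $J\colon[0,1]\to\R^d$ be a polynomial with $J(0)=J(1)=0$ whose values do not lie on a line, and let $a\in(0,1)$ satisfy $J''(a)\ne0$. Then there are a primitive $n\in\Z^d$ and densities $b,b_*\in(0,1)\setminus\{a\}$ with
\[
V(b)=\sigma>s_*=V(b_*).
\]
Moreover, for every $\eps>0$ there are $s\in(s_*,\sigma)$ and an admissible gas with flux $J$ that have the following properties.

{\rm(i)} Let $\varrho_0\colon\R\to(0,1)$ be smooth, equal to $b$ on $(-\infty,-1]$ and to $a$ on $[0,\infty)$. Start the gas from the product measure with density $\varrho_0(n\cdot x/N)$. For every $t>0$,
\[
N^{-d}\sum_x\eta_{Nt}(x)\,\delta_{x/N}\longrightarrow a\,dy\qquad\text{on }\{n\cdot y>st\},
\]
vaguely in probability as $N\to\infty$. If $t>1/(|b-a|(\sigma-s))$, the entropy solution of \eqref{eq:cl} with data $\varrho_0(n\cdot y)$ is not almost everywhere equal to $a$ on this half-space. Thus no subsequence converges to the entropy solution.

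{\rm(ii)} Start the gas from Riemann data $(b_*,a)$. Let $U=b_*$ on $(-\infty,s_*)$ and $U=a$ on $[s_*,\infty)$. Then $U(n\cdot y/t)$ is a weak solution of \eqref{eq:cl} that violates Oleinik's condition, and for every $M$
\[
\limsup_{t\to\infty}\frac1t\sum_{|k|\le Mt}\big|\bar u_t(k)-U(k/t)\big|^2\le\eps .
\]
\end{theorem}
\begin{proof}
Define a continuous curve $\mathbf W\colon[0,1]\to\R^d$ by \eqref{eq:VW}, with $J$ in place of $f$. Then $W=n\cdot\mathbf W$, and Taylor expansion gives $\mathbf W'(a)=J''(a)/3\ne0$. Let $\mathcal T$ be the convex hull of $\mathbf W(0)$, $\mathbf W(a)$ and $\mathbf W(1)$. We claim that the curve leaves $\mathcal T$.

If $\mathcal T$ is a non-degenerate triangle, this is clear, since a curve cannot pass through a vertex with non-zero velocity and stay inside. Otherwise $\mathcal T$ lies on a line. If the curve stayed in $\mathcal T$, then $n'\cdot\mathbf W$ would be constant for every $n'$ orthogonal to this line. Differentiating \eqref{eq:VW} shows that $n'\cdot J$ would then be affine, hence zero. So the values of $J$ would lie on a line, contrary to assumption.

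Separate a point of the curve strictly from $\mathcal T$ by a primitive integer vector $n$. Then $W$ attains its maximum $s_*$ at some $b_*\notin\{0,a,1\}$, and $s_*$ exceeds $V(0)$, $V(a)$ and $V(1)$. By \eqref{eq:VW}, the equation $W'(b_*)=0$ means that $V(b_*)=s_*$. This is the Rankine--Hugoniot condition for $U$.

Now $s_*$ is an average of $V$ between $a$ and $b_*$, and $V(a)<s_*$. So $V>s_*$ somewhere between $a$ and $b_*$. Hence $U$ violates Oleinik's condition, and $\sigma>s_*$. Any maximum point $b$ of $V$ lies in $(0,1)\setminus\{a\}$.

Choose $s\in(s_*,\sigma)$ with $(s-s_*)(1+H(a|b_*))\le\eps$, and take the gas of Theorem \ref{thm:speed}.

In (i), the initial law is $\nu_a$ on $\{n\cdot x>0\}$. The convergence follows from Theorem \ref{thm:speed} and the law of large numbers for $\xi_{Nt}$.

The entropy solution is a function of $t$ and $n\cdot y$, and it solves the one-dimensional conservation law with flux $f$. For this law, the jump from $b$ to $a$ with speed $\sigma$ is an entropy solution. By $L^1$ contraction \cite{Kr}, the two solutions differ by at most one in $L^1(\R)$ at all times. If ours were equal to $a$ on $(st,\sigma t)$, we would get $|b-a|(\sigma-s)t\le1$. This proves (i).

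In (ii), Theorem \ref{thm:speed} shows that the terms with $k\ge st$ are negligible. The terms with $s_*t\le k<st$ contribute at most $s-s_*$. The remaining ones contribute at most $(s-s_*)H(a|b_*)$, by Proposition \ref{prop:lower} and the inequality $H(\rho|b_*)\ge(\rho-b_*)^2$.
\end{proof}

\begin{remark}
In the plane, take $J=(\rho-\rho^3,\ 2\rho-3\rho^2+\rho^3)$, whose components are both strictly concave. Let $n=(1,-1)$ and $a=\frac12+\alpha$ with $0<|\alpha|<\frac12$. Then $V(\frac12+p)=\frac12-2(p^2+p\alpha+\alpha^2)$, and
\[
\int_a^{1/2+p}\big(V-\tfrac12+2\alpha^2\big)(\rho-a)h''\,d\rho=-\int_{\alpha^2}^{p^2}\frac{z-\alpha^2}{1/4-z}\,dz\le0 .
\]
Hence $s_*=\frac12-2\alpha^2$ with $b_*=1-a$, while $\sigma=\frac12-\frac32\alpha^2$ with $b=\frac12-\frac\alpha2$. The offending shocks can thus be arbitrarily weak, with a gas that depends on $\alpha$.
\end{remark}

\begin{remark}
Our gases have a large range, and a rearrangement moves many particles at once. We have not shown that single-particle jumps suffice. Nor do we prove that these gases have a hydrodynamic limit behind the front; part {\rm(ii)} locates the mean density only up to $\eps$. For a flux with values on a line, the proof of {\rm(i)} applies whenever $s_*<\sigma$ for some $a$ and $n$. It gives nothing if $J$ is a fixed vector times a convex function, since then $s_*=\sigma$.
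\end{remark}

\end{document}
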